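# Finite generation and sharp vanishing for vector-valued Siegel modular forms of genus two in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ring of all vector-valued Siegel modular forms of genus two is not finitely generated over the complex numbers. We prove that it is finitely generated in every characteristic $p\geq5$, at every level prime to $p$. We compute the asymptotic dimension of the space of mod $p$ forms in every direction of the weight lattice. We also show that, for $k_1\geq k_2\geq 8$, the cuspidal coherent cohomology of weight $(k_1,k_2)$ is concentrated in degrees $[0,1]$, and that it is concentrated in degree $0$ if and only if $k_1\leq pk_2+1$. The main step is the construction of three flips of the flag bundle over the Siegel threefold.

## 1. Introduction

### 1.1. History and motivation

Fix a prime $p\geq5$ and an integer $N\geq3$ prime to $p$, and put $\Bbbk=\overline{\mathbb F}_p$. Let $X^\circ$ be a connected component of the moduli space of principally polarized abelian surfaces with full level $N$ over $\Bbbk$. Let $X$ be a smooth projective toroidal compactification whose boundary $D$ has strict normal crossings [FC90]. Write $\Omega$ for the Hodge bundle and $\omega=\det\Omega$. For $\lambda=(k_1,k_2)$ with $k_1\geq k_2$, put
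$$\nabla(\lambda)=\operatorname{Sym}^{k_1-k_2}\Omega\otimes\omega^{k_2},\qquad \nabla^{\rm sub}(\lambda)=\nabla(\lambda)(-D),\qquad M(\lambda)=H^0(X,\nabla(\lambda)).$$
Our weight $(k_1,k_2)$ is the weight $(-k_2,-k_1)$ of [Ale25].

Vanishing theorems give ranges of weights in which mod $p$ forms behave like complex ones. Lan and Suh [LS13] treat weights that are $p$-small up to a parallel weight. Alexandre [Ale25], building on [GK19] and [BGKS], removes this restriction with generalized Hasse invariants. In genus two, his results reach slopes $k_1/k_2$ up to about $p-1$. Such theorems are used, for example, in the study of Serre weights [Ort24]. For unitary Shimura varieties, the relevant ample cones are computed in [Yan25].

Beyond the slope $p$, the underlying positivity fails on the supersingular curves of Moret-Bailly [MB81]. Mod $p$ forms nevertheless exist on a much larger cone. Goldring and Koskivirta showed that their weights span the cone generated by $(1,1)$ and $(p,-1)$ [GK18], and that forms with $k_2<0$ are divisible by a partial Hasse invariant [GK22]. These results do not say how many forms there are beyond the slope $p$, how many of them lift to characteristic zero, or what kind of ring
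$$M=\bigoplus_{\lambda}M(\lambda)$$
they form. Over $\mathbb C$, Grundh showed that this ring is not finitely generated [vdG08, §25]. In characteristic $p$, finite generation was known for the much smaller subring of forms that come from the stack of $G$-zips [Kos19].

### 1.2. Main results

**Theorem** (Theorem 5.2). *The $\Bbbk$-algebra $M$ is finitely generated. The same holds at every level prime to $p$, including level one.*

The proof also counts the forms. Put $d=c_1(\omega)^3=|\mathrm{Sp}_4(\mathbb Z/N)|/2880$ and
$$m_1=p,\qquad m_2=p^2,\qquad m_3=\frac{p^2(p+1)}{p-1},$$
$$\kappa_1=\frac{p^2-1}{4p^3},\qquad \kappa_2=\frac{p^2+1}{4p^4(p+1)},\qquad \kappa_3=-\frac{(p-1)^3}{4p^4(p^2+2p-1)},$$
$$\kappa_0=\kappa_1+\kappa_2+\kappa_3=\frac{p^5+3p^4-p+1}{4p^3(p+1)(p^2+2p-1)}.$$
With $x_+=\max(x,0)$, define for $k_1\geq k_2$
$$v(k_1,k_2)=\begin{cases}2k_1k_2(k_1^2-k_2^2)+\sum_{i=1}^3\kappa_i\,(k_1-m_ik_2)_+^4&\text{if }k_2\geq0,\\[2pt] \kappa_0\,(k_1+pk_2)_+^4&\text{if }k_2\leq0.\end{cases}$$

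**Theorem** (Theorem 5.4). *For every $\lambda=(k_1,k_2)$ with $k_1\geq k_2$,*
$$\dim M(n\lambda)=\frac d{24}\,v(\lambda)\,n^4+O(n^3).$$

The term $2k_1k_2(k_1^2-k_2^2)$ is the answer in characteristic zero. The other terms count forms that do not lift. The next theorem locates the first weight at which such cusp forms appear, independently of the level.

**Theorem** (Theorem 6.2 and Corollary 6.3). *Let $k_1\geq k_2\geq8$. Then $H^i(X,\nabla^{\rm sub}(\lambda))=0$ for $i\geq2$, and the following are equivalent:*

1. *$H^1(X,\nabla^{\rm sub}(\lambda))=0$;*
2. *every mod $p$ cusp form of weight $\lambda$ lifts to characteristic zero;*
3. *$k_1\leq pk_2+1$.*

We do not treat $p=2,3$ or genus $g\geq3$, and we do not bound the weights of the generators of $M$.

### 1.3. Overview of the strategy

The spaces $M(\lambda)$ are spaces of sections of line bundles on the flag bundle $Y\to X$, which is a fourfold. We first construct a minimal compactification $Y_0$ of its interior. We then let the slope $k_1/k_2$ increase. Each time ampleness is lost, we contract with Keel's theorem [Kee99] and flip. The outcome is a chamber decomposition of the kind studied in [HK00]:

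| slope | locus that is modified | replaced by |
|---|---|---|
| $m_1$ | Moret-Bailly curves $C$ | surfaces $\mathbb P(1,1,2)$ |
| $m_2$ | fibres $F$ over superspecial points | surfaces |
| $m_3$ | a surface $E$ over the non-ordinary locus | curves |
| $\infty$ | the divisor $Z$ of a partial Hasse invariant | points |

Two Hasse invariants reduce every positivity question to the surface $E$. No general theorem provides the flips, so we construct them by hand.

The difficult flip is the second. It requires a section of a negative line bundle near $F$ that is not a Hasse invariant. We use the Gauss–Manin connection to show that the conjugate filtration is constant to order $p^2$ in suitable coordinates. This gives the section on a thickening of $E$, and the thickening is large enough for a Frobenius power of the section to extend.

The vanishing theorem uses only the first chamber and a Koszul resolution of $C$.

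### 1.4. Organization of the paper

Section 2 describes the flag bundle and its small strata. Section 3 constructs $Y_0$ and collects the tools for contracting and flipping. The three flips are built in Section 4. Section 5 proves finite generation and the dimension formula, and Section 6 proves the vanishing theorem.

## 2. Recollection on the flag bundle

### 2.1. The Hodge flag and the conjugate flag

Let $H$ be the canonical extension to $X$ of the first de Rham cohomology. It is a symplectic bundle of rank four, and $\Omega\subset H$ is Lagrangian with quotient $\Omega^\vee$. The conjugate filtration is a second Lagrangian subbundle $\Omega'$. It comes with a $p$-linear map $\gamma:\Omega^\vee\to\Omega'$ that induces an isomorphism $\mathrm{Fr}^*\Omega^\vee\simeq\Omega'$. See [GK19, Theorem 6.2.1] for the extension over $D$. Over $X^\circ$, the sections $\gamma(e)$ are horizontal for the Gauss–Manin connection.

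The composite $A:\Omega^\vee\to\Omega'\to\Omega^\vee$ is the $p$-th power map on the Lie algebra of the universal semi-abelian scheme. It is nilpotent exactly at the supersingular points of $X^\circ$, and zero exactly at the superspecial points. It is bijective where the fibre is a torus.

Let $\pi:Y\to X$ be the bundle of lines $P\subset\Omega$. We omit $\pi^*$ from the notation. For $(k_1,k_2)\in\mathbb Z^2$, put
$$\mathcal L(k_1,k_2)=(\Omega/P)^{k_1}\otimes P^{k_2}.$$
Then $R\pi_*\mathcal L(\lambda)=\nabla(\lambda)$ if $k_1\geq k_2$, and $\pi_*\mathcal L(\lambda)=0$ otherwise. Thus $M=\bigoplus_{\lambda\in\mathbb Z^2}H^0(Y,\mathcal L(\lambda))$, and this ring is a domain. The Kodaira–Spencer isomorphism gives $\Omega^4_Y(\log D)=\mathcal L(2,4)$.

Let $P'\subset\Omega'$ be the line spanned by $\gamma(P^\perp/\Omega)$. Then $P'\simeq\mathcal L(-p,0)$ and $\Omega'/P'\simeq\mathcal L(0,-p)$. We will use the rank two bundles
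$$W=P^\perp/P,\qquad W'=P'^\perp/P'.$$
Over $X^\circ$, the bundle $W'$ inherits a connection for which $\Omega'/P'$ is horizontal.

An *adapted frame* is a local symplectic basis $\varepsilon_1,\varepsilon_2,e_1,e_2$ of $H$ on $Y$ such that $\langle\varepsilon_i,e_j\rangle=\delta_{ij}$, the line $P$ is spanned by $\varepsilon_2$, and $\Omega$ is spanned by $\varepsilon_1,\varepsilon_2$. In such a frame we write
$$\gamma(e_1)=a\,e_1+z\,e_2+b\,\varepsilon_1+c\,\varepsilon_2,\qquad \gamma(e_2)=a'e_1+z'e_2+b'\varepsilon_1+c'\varepsilon_2 .$$
The first vector spans $P'$. Since $\Omega'$ is Lagrangian,
$$ba'+cz'=ab'+zc'.\tag{2.1}$$

The expression $z=e_1\wedge A(e_1)$ defines a form $z\in M(p,-1)$, the partial Hasse invariant. Moreover $e_1\wedge A^2(e_1)=zw$, where
$$w=a^p+z^{p-1}z'.\tag{2.2}$$
This defines a form $w\in M(p^2-p,0)$.

### 2.2. Four strata

Consider the following closed subschemes of $Y$:
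$$\begin{aligned}
Z&=\{P'\subset P^\perp\}=\{z=0\}, & C&=\{P'=P\}=\{z=a=b=0\},\\
E&=\{P'\subset\Omega\}=\{z=a=0\}, & F&=\{\Omega'=\Omega\}=\{z=a=z'=a'=0\}.
\end{aligned}$$
They are closures of flag strata in the sense of [EvdG09].

**Proposition 2.1.**

1. *The divisor $Z$ is reduced, and each of its components dominates $X$. The common zero set of $z$ and $w$ is $E$.*
2. *The scheme $E$ is a smooth surface. The subschemes $C$ and $F$ are smooth curves on $E$ that meet transversally and lie over $X^\circ$.*
3. *We have $\mathcal O_E(C)=\mathcal L(p+1,0)|_E$ and $\mathcal O_E(F)=\mathcal L(-p-1,p-1)|_E$.*

*Proof.* The form $z$ vanishes on a whole fibre of $\pi$ only where $A=0$, and it has $p+1$ simple zeros on an ordinary fibre. Together with (2.2), this gives (1).

The relative position of the two flags defines a smooth morphism from $Y$ to the Bruhat stack of $\mathrm{Sp}_4$ ([Zha18], [And23]; see [Ale25, §4]). The schemes $E$, $C$ and $F$ are the preimages of a Schubert surface and of two Schubert curves. That surface is a $\mathbb P^1$-bundle over $\mathbb P^1$, and the two curves are a fibre and a section. On $C\cup F$ the map $A$ is nilpotent, so these curves lie over $X^\circ$. This proves (2).

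On $E$, the curve $C$ is the zero scheme of $P'\to\Omega/P$. The curve $F$ is the zero scheme of
$$\Omega'/P'\longrightarrow P'^\perp/\Omega=(\Omega/P')^\vee=\mathcal L(-p-1,-1).$$
This proves (3). ∎

We denote by $C_j$ and $F_i$ the components of $C$ and $F$. Each $F_i$ is a fibre of $\pi$, on which $\mathcal L(\lambda)$ has degree $k_1-k_2$. Hence, on $E$,
$$C\cdot F_i=p+1,\qquad F_i^2=-2p.\tag{2.3}$$

**Proposition 2.2.**

1. *The curve $C_j$ is isomorphic to $\mathbb P^1$, and $\mathcal L(k_1,k_2)$ has degree $pk_2-k_1$ on it.*
2. *The bundle $W|_{C_j}=W'|_{C_j}$ is trivial. Its line subbundle $\Omega'/P'$ defines a purely inseparable map $C_j\to\mathbb P^1$ of degree $p^2$.*
3. *The conormal bundle of $C_j$ in $Y$ is $\mathcal O(p)^2\oplus\mathcal O(2p)$, and $z$ generates the last summand.*

*Proof.* The curve $C$ is the zero scheme of $P'\to H/P$, so its conormal bundle is $P^\perp\otimes P'$. On $C$, the bundle $\mathcal L(p,1)=P\otimes P'^{-1}$ is trivial. By adjunction, the canonical bundle of $C$ is $\mathcal L(3p+2,3)\simeq\mathcal L(2,0)$. The bundle $\omega\simeq\mathcal L(1-p,0)$ has positive degree on $C_j$, because $C_j$ lies over $X^\circ$ and is not a fibre of $\pi$. So $C_j\simeq\mathbb P^1$, and $\mathcal L(1,0)$ has degree $-1$. This proves (1).

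For (2), recall that each component of the supersingular locus is covered by a family $\mathcal A\to\mathbb P^1$ of quotients of a fixed superspecial surface $\mathcal A_0$ by subgroups $\alpha_p$ [MB81, KO87]. Take such a family covering $\pi(C_j)$. At a general point of $C_j$ we have $P=\Omega\cap\Omega'$, so the family lifts to a surjection $\mathbb P^1\to C_j$.

Let $(\mathsf M_0,\mathsf F,\mathsf V)$ be the contravariant Dieudonné module of $\mathcal A_0$, so that $\mathsf F\mathsf M_0=\mathsf V\mathsf M_0$. The points of $\mathbb P^1$ correspond to the modules $\mathsf M$ lying strictly between $\mathsf F\mathsf M_0$ and $\mathsf M_0$. At such a point,
$$H=\mathsf M/p\mathsf M,\qquad \Omega=\mathsf V\mathsf M/p\mathsf M,\qquad \Omega'=\mathsf F\mathsf M/p\mathsf M.$$
Pullback along the isogeny is a map $H\to(\mathsf M_0/p\mathsf M_0)\otimes\mathcal O$ of constant rank three. At a general point its kernel is $\Omega\cap\Omega'=P$, and it sends $P^\perp=\Omega+\Omega'$ onto $\mathsf F\mathsf M_0/p\mathsf M_0$. It therefore identifies the pullback of $W$ with the constant bundle with fibre $\mathsf F\mathsf M_0/p\mathsf M_0$.

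It follows that $W|_{C_j}$ is trivial. The line $\Omega'/P'$ corresponds to $\mathsf F\mathsf M/p\mathsf M_0$, which determines $\mathsf M$. So the map in (2) is injective on points. Its degree is $p^2$ by (1), and hence it is purely inseparable.

Finally, the conormal bundle is an extension of $W\otimes P'=\mathcal O(p)^2$ by $P\otimes P'=\mathcal O(2p)$, and such an extension splits. ∎

## 3. Positive automorphic line bundles and contractions

### 3.1. Semi-ample line bundles in positive characteristic

We use two semi-ampleness theorems. Subvarieties are understood to be irreducible and of positive dimension.

**Proposition 3.1** (Keel). *Let $V$ be a normal projective variety over $\Bbbk$, let $L$ be a $\mathbb Q$-Cartier class, and let $\Sigma\subsetneq V$ be a closed subset without isolated points. Assume that $L$ is numerically trivial on $\Sigma$ and big on every subvariety not contained in $\Sigma$. Then $L$ is semi-ample. The associated morphism $V\to\bar V$ contracts the connected components of $\Sigma$ to distinct points and is an isomorphism elsewhere. In particular, $L$ is ample if $\Sigma$ is empty.*

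*Proof.* The class $L$ is nef, with exceptional locus $\Sigma$. Its restriction to $\Sigma$ is torsion, because $\Bbbk=\overline{\mathbb F}_p$. Apply [Kee99, Theorem 0.2] and Zariski's main theorem. ∎

**Proposition 3.2** ([CT20, Theorem 1.1]). *Let $f$ be a projective morphism of excellent $\mathbb F_p$-schemes. A line bundle that is semi-ample on every fibre of $f$ is $f$-semi-ample.*

### 3.2. A minimal compactification of the flag bundle

Let $X^{\min}$ be the minimal compactification of $X^\circ$.

**Proposition 3.3.** *There is a normal projective variety $Y_0$ over $X^{\min}$ and a birational morphism $Y\to Y_0$, which is an isomorphism over $X^\circ$, such that every $\mathcal L(\lambda)$ descends to a $\mathbb Q$-Cartier class $\mathcal L_0(\lambda)$. The class $\mathcal L_0(m,1)$ is ample for rational $m>1$ close to $1$.*

*Proof.* We show that $\mathcal L(1,0)$ is semi-ample on every fibre of $Y\to X^{\min}$. In characteristic $p$ this can be tested on reduced geometric fibres. It is clear over $X^\circ$.

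Over a point of a one-dimensional boundary stratum, the reduced fibre of $X$ is an elliptic curve. On it, $\Omega$ is an extension of $\mathcal O$ by $\mathcal O$, which splits after pullback by multiplication by $p$. Over a zero-dimensional stratum, $A$ is bijective, so a finite étale cover of the fibre trivializes $\Omega$. In both cases, $\mathcal L(1,0)$ becomes globally generated on a finite flat cover of the fibre of $Y$. Taking norms shows that it is semi-ample.

By Proposition 3.2, $\mathcal L(1,0)$ is semi-ample over $X^{\min}$. Let $Y\to Y_0$ be the associated contraction. The last assertion holds because $\omega=\mathcal L(1,1)$ is ample on $X^{\min}$. ∎

### 3.3. Models and flips

**Definition 3.4.** A *model* is a normal projective variety $V$, isomorphic to $Y_0$ in codimension one, on which the transforms $\mathcal L_V(\lambda)$ of the classes $\mathcal L_0(\lambda)$ are $\mathbb Q$-Cartier.

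For sufficiently divisible $\lambda$, we have $H^0(V,\mathcal L_V(\lambda))=M(\lambda)$. So every form has a zero set on $V$. We write $B_V$ for the common zero set of $z$ and $w$. All its components have dimension at least two. The symbol $\mathcal L_V(\infty,1)$ stands for $\mathcal L_V(1,0)$.

**Lemma 3.5.** *Let $V$ be a model on which $\mathcal L_V(m_0,1)$ is ample, and let $1\leq m_0<m<\infty$.*

1. *The class $\mathcal L_V(m,1)$ is big on every subvariety not contained in $B_V$.*
2. *Suppose that $B_V=\iota(E)$ for a morphism $\iota:E\to V$. Suppose also that, for some $m'$ with $m<m'\leq\infty$, the class $\iota^*\mathcal L_V(m',1)$ is that of an effective $\mathbb Q$-divisor with support $\Gamma$. Then $\mathcal L_V(m,1)$ is big on every subvariety not contained in $\iota(\Gamma)$.*

*Proof.* The weight $(m,1)$ is a positive combination of $(m_0,1)$ and the weight of $z$. It is also a positive combination of $(m_0,1)$ and the weight of $w$. The sum of a big class and an effective class is big, which proves (1).

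For (2), a subvariety of $\iota(E)$ is the generically finite image of a subvariety of $E$. Argue there in the same way, writing $(m,1)$ as a positive combination of $(m_0,1)$ and $(m',1)$. ∎

Suppose that $\mathcal L_V(m,1)$ defines a contraction $\varphi:V\to\bar V$ as in Proposition 3.1, with $\Sigma$ of codimension at least two. For a point of $\varphi(\Sigma)$, let $R$ be the completed local ring of $\bar V$, and put $\widehat V=V\times_{\bar V}\operatorname{Spec}R$.

The *flip* of $\varphi$ is
$$V^+=\operatorname{Proj}\bigoplus_n\varphi_*\mathcal L_V(np,-n),$$
where $n$ runs over the multiples of a sufficiently divisible integer. It exists when this algebra is finitely generated, and this can be checked on each $\widehat V$. In that case $V^+$ is a model [KM98, Lemma 6.2]. The class $\mathcal L_{V^+}(m,1)$ is semi-ample, and $\mathcal L_{V^+}(m',1)$ is ample for $m'$ slightly larger than $m$.

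The following construction is standard.

**Lemma 3.6.** *Suppose that on each $\widehat V$ there are sections $g_1,\dots,g_r$ of a positive power of $\mathcal L_V(p,-1)$, with $r\leq3$, whose common zero set is the closed fibre. Then the flip exists. Over $\operatorname{Spec}R$, it is the normalization of the closure of the graph of $[g_1:\dots:g_r]$ in $\mathbb P^{r-1}_R$.*

*Proof.* This normalization is isomorphic to $\operatorname{Spec}R$ outside its closed fibre, which has dimension at most $r-1\leq2$. So it is isomorphic to $\widehat V$ in codimension one. The given power of $\mathcal L_V(p,-1)$ corresponds to the ample bundle $\mathcal O(1)$, so its section algebra is finitely generated. ∎

## 4. Three flips

We construct models $Y_1,Y_2,Y_3$ and write $\mathcal L_i=\mathcal L_{Y_i}$.

### 4.1. The slope $p$

**Proposition 4.1.** *The class $\mathcal L_0(m,1)$ is ample for $1<m<p$. The class $\mathcal L_0(p,1)$ is semi-ample and contracts exactly $C$.*

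*Proof.* Apply Lemma 3.5(2) to $E\to Y_0$, with $m'=\infty$ and $\Gamma=C$, as Proposition 2.1(3) allows. The degree of $\mathcal L_0(m,1)$ on $C_j$ is $p-m$. Conclude by Proposition 3.1. ∎

Fix $C_j$. Let $\widehat Y\to\operatorname{Spec}R$ be the corresponding base change of this contraction, and let $I$ be the ideal of $C_j$. Put $\mathcal O(1)=\mathcal L(-1,0)$. By Proposition 2.2,
$$H^1\big(C_j,\ I^n/I^{n+1}\otimes\mathcal O(l)\big)=0\qquad\text{for }l\geq-np-1.$$
By the theorem on formal functions, the following objects therefore lift to $\widehat Y$:

- trivializations of $W$, $W'$ and $\mathcal L(p,1)$ on $C_j$;
- a basis $y_0,y_1$ of $H^0(C_j,\mathcal O(1))$;
- generators of the three summands of $I/I^2$, which give sections $u_0,u_1$ of $I(-p)$ and $u_2$ of $I(-2p)$.

We identify $\mathcal L(p,-1)$ with $\mathcal O(-2p)$ and take $u_2=z$.

These sections identify the formal completion of $Y$ along $C_j$ with the formal completion of the total space of $\mathcal O(-p)^2\oplus\mathcal O(-2p)$ along its zero section. Grade $\Bbbk[y_0,y_1,u_0,u_1,u_2]$ with weights $(1,1,-p,-p,-2p)$. Then $H^0(\widehat Y,\mathcal O(l))$ is the completion of the part of degree $l$. In particular, $R$ is the completion of the part of degree $0$.

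**Proposition 4.2.** *The flip $Y_1$ of the contraction of $C$ exists and has the following properties.*

1. *Near the flipped locus, $Y_1$ is Cohen–Macaulay, and $z$ and $w$ are sections of line bundles.*
2. *The rational map $\iota_1:E\to Y_1$ is a morphism. It is injective on the part of $E$ over $X^\circ$, and $B_{Y_1}=\iota_1(E)$.*
3. *In $\operatorname{Pic}(E)\otimes\mathbb Q$, we have*
$$\iota_1^*\mathcal L_1(k_1,k_2)=\frac{m_3k_2-k_1}{p(p+1)}\,C+\frac{k_2}{p-1}\,F.\tag{4.1}$$

*Proof.* The $R$-algebra $\bigoplus_nH^0(\widehat Y,\mathcal O(-2pn))$ is generated by $u_0^2,u_0u_1,u_1^2,u_2$. So the flip exists. Over $R$, it is the base change of the toric variety $(\mathbb A^5\setminus\{u=0\})/\mathbb G_m$. Its reduced closed fibre is $\mathbb P(1,1,2)$, with coordinates $u_0,u_1,u_2$.

Toric varieties are Cohen–Macaulay. The classes $\mathcal L_1(p,1)$ and $\mathcal L_1(p,-1)$ are Cartier near the closed fibre, and the weight of $w$ is $\frac{p-1}2\big((p,1)+(p,-1)\big)$. This proves (1).

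The four generators generate the ideal $(z)+I^2$, which restricts to $\mathcal O_E(-2C)$ on $E$. So $\iota_1$ is a morphism, and
$$\iota_1^*\mathcal L_1(p,-1)=\mathcal L(p,-1)|_E-2C,\qquad \iota_1^*\mathcal L_1(p,1)=\mathcal L(p,1)|_E.$$
Together with Proposition 2.1(3), this gives (3).

The first of these two classes has degree $-2p+2(p+1)=2$ on $C_j$. Hence $\iota_1$ maps $C_j$ bijectively onto the curve $\{u_2=0\}$, which is the zero set of $z$ in $\mathbb P(1,1,2)$. This proves (2). ∎

### 4.2. The slope $p^2$

Put $F_i'=\iota_1(F_i)$. These curves are disjoint. By (2.3) and (4.1),
$$\deg\mathcal L_1(k_1,k_2)|_{F_i'}=\frac{p^2k_2-k_1}{p}.\tag{4.2}$$

**Proposition 4.3.** *The class $\mathcal L_1(m,1)$ is ample for $p<m<p^2$. The class $\mathcal L_1(p^2,1)$ is semi-ample and contracts exactly the curves $F_i'$.*

*Proof.* By (4.1), we can apply Lemma 3.5(2) with $m'=m_3$ and $\Gamma=F$. Conclude by (4.2) and Proposition 3.1. ∎

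The sections $z$ and $w$ cut out the surface $\iota_1(E)$. To flip $F_i'$, we need a third section that cuts out $F_i'$ on this surface. The difficulty lies at the points of $C\cap F$: a function on $Y$ near such a point need not be regular on $Y_1$. The next lemma deals with this.

Let $I_F$ be the ideal of $F$, and let $I_F^{[q]}$ be the ideal generated by the $q$-th powers of its elements.

**Lemma 4.4.** *Let $o\in C_j\cap F$. There is a basis $x,x'$ of $W'$ over $\widehat Y$ such that, near $o$, the line $\Omega'/P'$ is spanned by $x+\tau x'$ with $\tau\in I_F^{[p^2]}$.*

*Proof.* Choose $y_1$ vanishing at $o$, and put
$$t=y_1/y_0,\qquad s_0=u_0y_0^p,\qquad s_1=u_1y_0^p,\qquad s_2=u_2y_0^{2p}.$$
The completed local ring at $o$ is $\Bbbk[[t,s_0,s_1,s_2]]$. Since $F$ is not tangent to $C_j$, one of the elements $s_l\in R$ restricts to a uniformizer of $F$ at $o$. After replacing $y_1$ by $y_1-ry_0$ for a suitable $r\in R$, we may therefore assume that $t\in I_F$.

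Call a monomial $t^ns_0^{\alpha_0}s_1^{\alpha_1}s_2^{\alpha_2}$ *good* if
$$n\leq p(\alpha_0+\alpha_1+2\alpha_2).$$
This is the condition that it be regular in the chart $y_1\neq0$ as well. Thus $R$ is the ring of series in good monomials. Similarly, expand a regular $1$-form on the formal completion along $C_j$ in the basis $dt/t$, $ds_l/s_l$. Its coefficients involve only good monomials different from $1$.

Choose a basis $x,x'$ of $W'$ over $\widehat Y$ such that $x$ spans $\Omega'/P'$ at $o$, and define $\tau$ as in the statement. The good part $\tau_0$ of $\tau$ lies in the maximal ideal of $R$. After replacing $x$ by $x+\tau_0x'$, we may assume that $\tau$ contains no good monomial. By Proposition 2.2(2), $\tau|_{C_j}$ vanishes to order exactly $p^2$ at $o$.

Since $\Omega'/P'$ is horizontal, $\tau$ satisfies a Riccati equation
$$d\tau=\theta_0+\theta_1\tau+\theta_2\tau^2.$$
The $\theta_l$ are linear combinations of entries of the connection matrix, so they are regular $1$-forms on the formal completion along $C_j$.

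Let $\mu=t^ns^\alpha$ be the smallest monomial of $\tau$ for the lexicographic order on $(n,\alpha_0,\alpha_1,\alpha_2)$. It does not occur in $\theta_0$, because it is not good. It does not occur in $\theta_1\tau+\theta_2\tau^2$, all of whose monomials are larger than $\mu$. Hence $d\mu=0$, so all exponents of $\mu$ are divisible by $p$.

If $\alpha=0$, then $\mu$ occurs in $\tau|_{C_j}$, so $n\geq p^2$. If $\alpha\neq0$, then some $\alpha_l$ is at least $p$, and $n>p^2$ because $\mu$ is not good. In both cases $t^{p^2}$ divides $\tau$. By faithful flatness of completion, $\tau\in I_F^{[p^2]}$ in the local ring of $\widehat Y$ at $o$. ∎

**Lemma 4.5.** *Let $T$ be the subscheme $\{z^2=w^p=0\}$ of a neighbourhood of $F_i'$ in $Y_1$. There is an effective Cartier divisor $\Delta$ on $T$, with support $F_i'$, such that $\iota_1^*\Delta=F_i$.*

*Proof.* By Proposition 4.2, $T$ is a Cohen–Macaulay surface. On $Y$, consider the map
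$$\Theta:W'\longrightarrow W\otimes\mathcal L(p,-1),\qquad \Theta(x)=z\,x-\langle\varepsilon_2,x\rangle\,\gamma(e_1)\ \bmod P.$$
It is well defined and independent of the adapted frame, because $z=\langle\varepsilon_2,\gamma(e_1)\rangle$. We have
$$\Theta(\gamma(e_2))=-(h\,e_1+G\,\varepsilon_1),\qquad h=az'-a'z,\qquad G=bz'-b'z.\tag{4.3}$$
In particular, the ideal $(G,h)$ does not depend on the frame.

*Step 1: away from $C$.* At a point of $F_i\setminus C$, the varieties $Y$ and $Y_1$ agree and $b$ is a unit. From (2.1) we obtain $I_F=(a,z,G)$ and
$$b^2h=(ab+cz)\,G+(b'c-bc')\,z^2.$$
By (2.2), $a^{p^2}\in(z^2,w^p)$. So the following relations hold in $\mathcal O_T$:
$$h\in I_F\cdot G,\qquad I_F^{[p^2]}=(G^{p^2}).\tag{4.4}$$
Thus $(G,h)\mathcal O_T=(G)$ defines a Cartier divisor on $T$ along $F_i\setminus C$, and its restriction to $E$ is $F_i\setminus C$. Let $\Delta$ be its scheme-theoretic closure in $T$.

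*Step 2: at a point $o\in F_i\cap C_j$.* Take $x$ as in Lemma 4.4. Choose a linear form $\xi:W\to\mathcal O$ over $\widehat Y$ such that $\xi(\varepsilon_1)$ is a unit at $o$. Put
$$g_o=\xi(\Theta(x))\in H^0(\widehat Y,\mathcal L(p,-1)).$$
This section is defined on all of $\widehat Y$. It is therefore also a section of $\mathcal L_1(p,-1)$ on the base change of $Y_1$ to $R$. We claim that it defines the base change of $\Delta$ near $\iota_1(o)$.

On $E$, we have $\gamma(e_1)=b\varepsilon_1+c\varepsilon_2$, and $c$ is a unit at $o$. Since $x$ is orthogonal to $\gamma(e_1)$, we get
$$\Theta(x)|_E=c^{-1}b^2\langle\varepsilon_1,x\rangle\,\varepsilon_1.$$
Now $\iota_1^*\mathcal L_1(p,-1)=\mathcal L(p,-1)(-2C)$, and $b$ is a local equation of $C$ on $E$. So $\iota_1^*g_o$ is a unit times $\langle\varepsilon_1,x\rangle$.

This function vanishes along $F_i$, where $x$ spans $\Omega'/P'=\Omega/P'$. On $C_j$, it is the image of the nonzero constant section $x$ under $W\to\mathcal O(1)$, so its zero at $o$ is simple. Hence $\iota_1^*g_o$ is a local equation of $F_i$. In particular, near $\iota_1(o)$, the section $g_o$ cuts out on $T$ a Cartier divisor supported on the branch of $F_i'$.

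At the generic point of this branch, Lemma 4.4 and (4.3) give
$$g_o\equiv(\text{unit})\cdot\big(\xi(\varepsilon_1)G+\xi(e_1)h\big)\pmod{I_F^{[p^2]}}.$$
By (4.4), $g_o$ is a unit times $G$ in the local ring of $T$ at this point. Neither $\{g_o=0\}$ nor the base change of $\Delta$ has an embedded point, so they coincide. By faithfully flat descent, $\Delta$ is Cartier at $\iota_1(o)$. ∎

**Proposition 4.6.** *The flip $Y_2$ of the contraction of the curves $F_i'$ exists. The rational map $\iota_2:E\to Y_2$ is a morphism, $B_{Y_2}=\iota_2(E)$, and*
$$\iota_2^*\mathcal L_2(k_1,k_2)=\frac{m_3k_2-k_1}{p(p+1)}\Big(C+\frac{p+1}{2p}F\Big).\tag{4.5}$$

*Proof.* Let $\widehat V$ be the base change of $Y_1$ to the completed local ring at the image of $F_i'$. We keep the names $T$ and $\Delta$ for their base changes.

The line bundle $\mathcal O_T(\Delta)$ extends to a line bundle $\mathcal N$ on $\widehat V$. Indeed, on the formal completion along $F_i'$, the obstruction lies in the $H^2$ of a sheaf on a one-dimensional space. Grothendieck's existence theorem then algebraizes the extension. By (2.3), $\mathcal N$ has degree $-2p$ on $F_i'$.

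Let $g$ be the section of $\mathcal N|_T$ that defines $\Delta$. If $q$ is a power of $p$, then $g^q$ is a section of $\mathcal N^q$ on $\{z^{2q}=w^{pq}=0\}$. The obstruction to extending it to $\widehat V$ lies in $H^1\big(\widehat V,(z^{2q},w^{pq})\mathcal N^q\big)$. Since $H^2$ of every coherent sheaf on $\widehat V$ vanishes, this group is a quotient of
$$H^1\big((\mathcal N\otimes\mathcal L_1(p,-1)^{-2})^q\big)\oplus H^1\big((\mathcal N\otimes\mathcal L_1(p^2-p,0)^{-p})^q\big).$$
By (4.2), the two line bundles whose $q$-th powers appear here have degrees
$$-2p+2(p+1)=2,\qquad -2p+p(p-1)=p(p-3)$$
on $F_i'$. Both degrees are positive because $p\geq5$, so both bundles are ample on $\widehat V$. By Serre vanishing, $g^q$ extends to a section $\tilde g$ when $q$ is large. The common zero set of $z$, $w$ and $\tilde g$ is $F_i'$.

A line bundle on $\widehat V$ of degree zero on $F_i'$ is torsion on the closed fibre. It is then semi-ample by Proposition 3.2, and hence torsion. The sections $z$, $w$ and $\tilde g$ belong to line bundles of negative degree. So suitable powers of them are sections of a single positive power of $\mathcal L_1(p,-1)$, and Lemma 3.6 gives the flip.

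On $E$, the resulting map to $\mathbb P^2$ is constant, equal to $[0:0:1]$. Since $E$ is normal, $\iota_2$ is a morphism, and it contracts each $F_i$. The set $B_{Y_2}$ meets the flipped locus in finitely many points and has no isolated point. So it equals $\iota_2(E)$.

Finally, $\iota_2^*\mathcal L_2(\lambda)$ differs from $\iota_1^*\mathcal L_1(\lambda)$ by a combination of the $F_i$, and it has degree zero on each $F_i$. By (2.3) and (4.1), this forces (4.5). ∎

### 4.3. The slope $m_3$

**Proposition 4.7.** *The class $\mathcal L_2(m,1)$ is ample for $p^2<m<m_3$. The class $\mathcal L_2(m_3,1)$ is semi-ample and contracts exactly $\iota_2(E)$. The flip $Y_3$ of this contraction exists, and $B_{Y_3}$ is empty. The class $\mathcal L_3(m,1)$ is ample for $m_3<m<\infty$, and $\mathcal L_3(1,0)$ is semi-ample.*

*Proof.* By (4.5), $\iota_2^*\mathcal L_2(m_3,1)=0$. The first assertion follows from Lemma 3.5(2), with $m'=m_3$ and $\Gamma=\emptyset$. The second follows from Lemma 3.5(1) and Proposition 3.1.

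The weight of $w$ is a positive combination of $(m_3,1)$ and $(p,-1)$. So we can apply Lemma 3.6 to powers of $z$ and $w$. The flip exists, and $z$ and $w$ have no common zero on it. Lemma 3.5(1) now gives ampleness for $m_3<m<\infty$.

The weight $(1,0)$ is a positive combination of an ample weight and $(p,-1)$. So $\mathcal L_3(1,0)$ is big on every subvariety not contained in $\{z=0\}$. On $\{z=0\}$, a power of it is trivialized by a power of $w$. It is therefore semi-ample by Proposition 3.1. ∎

## 5. The ring of modular forms

### 5.1. Finite generation

The following divisibility is due to Goldring and Koskivirta [GK22]. It can also be read on $Y_3$.

**Lemma 5.1.** *If $k_2\leq0$, then $M(k_1,k_2)=z^{-k_2}M(k_1+pk_2,0)$.*

*Proof.* On the divisor $\{z=0\}$ of $Y_3$, the class $\mathcal L_3(1,0)$ is trivial, so $\mathcal L_3(0,1)$ is ample. A form with $k_2<0$ thus vanishes on this divisor. By Proposition 2.1(1), it is divisible by $z$ on $Y$. Now iterate. ∎

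**Theorem 5.2.** *The $\Bbbk$-algebra $M$ is finitely generated. The same holds at every level prime to $p$.*

*Proof.* The rays through
$$(1,1),\quad(m_1,1),\quad(m_2,1),\quad(m_3,1),\quad(1,0)$$
cut the cone $k_1\geq k_2\geq0$ into four closed cones $\sigma_0,\dots,\sigma_3$. By Section 4, both extremal rays of $\sigma_i$ are semi-ample on $Y_i$. Choose weights $\lambda,\lambda'$ on these rays such that $\mathcal L_i(\lambda)$ and $\mathcal L_i(\lambda')$ are globally generated line bundles. By Zariski's lemma [HK00, Lemma 2.8], the ring
$$S_i=\bigoplus_{n,n'\geq0}M(n\lambda+n'\lambda')$$
is finitely generated.

The domain $\bigoplus_{\mu\in\sigma_i}M(\mu)$ is integral over $S_i$, since each homogeneous element has a power in $S_i$. Its fraction field is finitely generated over $\Bbbk$, being a subfield of $\Bbbk(Y)(t_1,t_2)$. By finiteness of integral closure, this domain is finite over $S_i$. By Lemma 5.1, $M$ is generated by these four domains and by $z$.

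At any other level prime to $p$, the ring of forms on a connected component is the ring of invariants of a finite group acting on $M$, for a suitable $N$. It is finitely generated by Noether's theorem. ∎

### 5.2. The dimension formula

Let $\ell_1$ and $\ell_2$ be the numerical classes of $\mathcal L(1,0)$ and $\mathcal L(0,1)$ on $Y$.

**Lemma 5.3.** *We have $\mathcal L(k_1,k_2)^4=2d\,k_1k_2(k_1^2-k_2^2)$. The curve $C$ has $(p^2-1)d/2$ components.*

*Proof.* Computing the total Chern class of $H$ with each of the two flags gives
$$(1-\ell_1^2)(1-\ell_2^2)=(1-p^2\ell_1^2)(1-p^2\ell_2^2).$$
So $\ell_1^2+\ell_2^2=0$ and $\ell_1^2\ell_2^2=0$. Then $d=\ell_1(\ell_1+\ell_2)^3=2\ell_1^3\ell_2$, which gives the first assertion.

The class of $C$ is $(p^2-1)\ell_1^2(p\ell_1-\ell_2)$. So $\omega$ has degree $(p^2-1)(p-1)d/2$ on $C$, and it has degree $p-1$ on each component. ∎

**Theorem 5.4.** *Let $\lambda=(k_1,k_2)$ with $k_1\geq k_2$, and let $\mu\in\mathbb Z^2$. Then*
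$$\dim M(n\lambda+\mu)=\frac d{24}\,v(\lambda)\,n^4+O(n^3).$$
*The same formula holds for cusp forms.*

*Proof.* Twisting $\mathcal L(n\lambda)$ by a fixed line bundle on $Y$ changes $h^0$ by $O(n^3)$. So we may ignore $\mu$ and $D$, and assume that $n$ is sufficiently divisible.

Let $f_i$ be the quartic form defined by $d\,f_i(\lambda)=\mathcal L_i(\lambda)^4$. For $\lambda\in\sigma_i$, the class $\mathcal L_i(\lambda)$ is semi-ample, so
$$\dim M(n\lambda)=\frac d{24}f_i(\lambda)\,n^4+O(n^3).$$
The form $f_0$ is given by Lemma 5.3.

For $i=1,2,3$, the models $Y_{i-1}$ and $Y_i$ map to a common variety on which the weight $(m_i,1)$ is ample. Both maps are isomorphisms outside finitely many points, and a general hyperplane section avoids these points. Hence
$$\mathcal L_{i-1}(m_i,1)\cdot\mathcal L_{i-1}(\lambda)^3=\mathcal L_i(m_i,1)\cdot\mathcal L_i(\lambda)^3$$
for every $\lambda$. So the derivative of $f_i-f_{i-1}$ in the direction $(m_i,1)$ vanishes, and
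$$f_i-f_{i-1}=\beta_i(k_1-m_ik_2)^4$$
for some constant $\beta_i$.

On $Y_3$, the divisors of $w$ and $z$ are disjoint, and $(k_1,k_2)=(k_1+pk_2)(1,0)-k_2(p,-1)$. So $f_3=\beta_0(k_1+pk_2)^4+\beta'k_2^4$ for some constants $\beta_0,\beta'$. We obtain the identity
$$2k_1k_2(k_1^2-k_2^2)+\sum_{i=1}^3\beta_i(k_1-m_ik_2)^4=\beta_0(k_1+pk_2)^4+\beta'k_2^4.$$

Compare the coefficients of $k_1^4$, $k_1^3k_2$, $k_1^2k_2^2$ and $k_1k_2^3$. The four resulting equations say that every cubic $Q(m)=m^3+q_2m^2+q_1m+q_0$ satisfies
$$\beta_0\,Q(-p)-\sum_{i=1}^3\beta_i\,Q(m_i)=\frac{1-q_1}2.$$
For $i=1,2,3$, take for $Q$ the cubic whose roots are $-p$ and the two $m_l$ with $l\neq i$. Then $q_1=p^4$ if $i=1$, and $q_1=-p^2$ if $i=2,3$. The corresponding values of $Q(m_i)$ are
$$2p^3(p^2+1),\qquad-2p^4(p+1),\qquad\frac{2p^4(p^2+1)(p^2+2p-1)}{(p-1)^3}.$$
This gives $\beta_i=\kappa_i$. The coefficient of $k_1^4$ then gives $\beta_0=\kappa_0$. The theorem follows for $k_2\geq0$, and Lemma 5.1 gives it for $k_2\leq0$. ∎

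**Remark 5.5.** Fix any integer $k_2$. By Theorem 5.4,
$$\dim M(k_1,k_2)=\frac{d\,\kappa_0}{24}\,k_1^4+O(k_1^3).$$
In characteristic zero, the corresponding dimension is $O(k_1^3)$. So the liftable forms make up a proportion $O(1/k_1)$ of the dimension.

## 6. Vanishing for automorphic vector bundles

Put $\mathcal L^{\rm sub}(\lambda)=\mathcal L(\lambda)(-D)$.

### 6.1. The Kodaira range

We use the theorem of Esnault and Viehweg [EV92, Proposition 11.5] in the same way as [Ale25, §5.3]. The pair $(Y,D)$ and the bundles $\mathcal L(\mu)$ lift to $W_2(\Bbbk)$, and $p>\dim Y$. The theorem then gives the following. If there is an effective divisor $D'$ with support $D$ such that $\mathcal L(n\mu)(-D')$ is ample for all large $n$, then
$$H^i\big(Y,\mathcal L^{\rm sub}(\mu+(2,4))\big)=0\qquad\text{for }i>0.$$

**Lemma 6.1.** *Let $k_2\geq8$. If $k_2-1\leq k_1\leq p(k_2-4)+1$, then $H^i(Y,\mathcal L^{\rm sub}(k_1,k_2))=0$ for $i\geq1$. If $k_1=k_2-2$, the same holds for $i\geq2$.*

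*Proof.* Some $\omega^r(-D')$, with $D'$ effective of support $D$, is ample on $X$ [FC90]. After replacing $D'$ by a multiple, some $\mathcal L(\nu)(-D')$ is therefore ample on $Y$.

In the first case, $\mu=(k_1-2,k_2-4)$ lies in the interior of $\sigma_0$. So $\mathcal L(n\mu-\nu)$ is nef for large $n$, by Proposition 4.1. Hence $\mathcal L(n\mu)(-D')$ is ample, and the theorem above applies.

In the second case, $R\pi_*\mathcal L(k_2-2,k_2)=\omega^{k_2-1}[-1]$. The same argument applies to the weight $(k_2-1,k_2-1)$. ∎

### 6.2. The exact threshold

**Theorem 6.2.** *Let $\lambda=(k_1,k_2)$ with $k_1\geq k_2\geq8$. Then $H^i(X,\nabla^{\rm sub}(\lambda))=0$ for $i\geq2$, and*
$$\dim H^1(X,\nabla^{\rm sub}(\lambda))\ \geq\ \frac{(p^2-1)d}{2}\,(k_1-pk_2-1)_+,$$
*with equality if $k_1\leq p(k_2+1)$. In particular, $H^1$ vanishes if and only if $k_1\leq pk_2+1$.*

*Proof.* We prove the following two assertions for all $k_2\geq8$, by induction on $k_1$.

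(a) If $k_1\geq k_2-2$, then $H^i(Y,\mathcal L^{\rm sub}(\lambda))=0$ for $i\geq2$.

(b) If $k_2-1\leq k_1\leq pk_2+1$, then $H^1(Y,\mathcal L^{\rm sub}(\lambda))=0$.

By Lemma 6.1, we may assume that $k_1\geq p(k_2-4)+2$. Since $p\geq5$ and $k_2\geq8$, this implies
$$k_1-3p\geq k_2-1.\tag{6.1}$$

The curve $C$ is the zero scheme of a regular section of a bundle of rank three. So we have a Koszul resolution
$$0\to K_3\to K_2\to K_1\to\mathcal O_Y\to\mathcal O_C\to0,\qquad K_r=\Lambda^r(P^\perp\otimes P').$$
The bundle $K_r$ is filtered by line bundles $\mathcal L(\nu)$ with the following weights:
$$\begin{array}{ll}
K_1:&(-p,1),\ (1-p,0),\ (-1-p,0),\\
K_2:&(1-2p,1),\ (-1-2p,1),\ (-2p,0),\\
K_3:&(-3p,1).
\end{array}$$

By (6.1), the induction hypothesis (a) applies to all the weights $\lambda+\nu$. So $H^i(K_r\otimes\mathcal L^{\rm sub}(\lambda))=0$ for $i\geq2$ and $r\geq1$. As $C$ is a curve disjoint from $D$, we deduce (a) for $\lambda$, together with an exact sequence
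$$H^1(K_1\otimes\mathcal L^{\rm sub}(\lambda))\longrightarrow H^1(Y,\mathcal L^{\rm sub}(\lambda))\longrightarrow H^1(C,\mathcal L(\lambda))\longrightarrow0.\tag{6.2}$$

By Proposition 2.2 and Lemma 5.3, the last group has dimension $\frac{(p^2-1)d}2(k_1-pk_2-1)_+$. If $k_1\leq p(k_2+1)$, the induction hypothesis (b) applies to the three weights $\lambda+\nu$ that come from $K_1$, so the first group in (6.2) vanishes. This proves (b) for $\lambda$, and (6.2) gives the remaining assertions of the theorem. ∎

**Corollary 6.3.** *For $k_1\geq k_2\geq8$, the cusp forms of weight $\lambda$ that lift to characteristic zero form a subspace of codimension $\dim H^1(X,\nabla^{\rm sub}(\lambda))$. Moreover, for $k_1\geq k_2>0$,*
$$\dim H^1(X,\nabla^{\rm sub}(n\lambda))=\frac d{24}\sum_{i=1}^3\kappa_i\,(k_1-m_ik_2)_+^4\;n^4+O(n^3).$$

*Proof.* In characteristic zero, $\nabla^{\rm sub}(\lambda)$ has no higher cohomology. This follows, for instance, from Theorem 6.2 at a large prime and semicontinuity. So the liftable forms span a space of dimension $\chi(\nabla^{\rm sub}(\lambda))$. In characteristic $p$, this Euler characteristic equals $h^0-h^1$ by Theorem 6.2. This proves the first assertion. The second follows from the same equality, Theorem 5.4, Lemma 5.3 and the Riemann–Roch theorem. ∎

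**Example 6.4.** Take $p=5$ and $N=3$, so that $d=18$. The three flips occur at the slopes $5$, $25$ and $75/2$. Every mod $5$ cusp form of weight $(k_1,8)$ with $8\leq k_1\leq41$ lifts to characteristic zero. In weight $(42,8)$, the liftable cusp forms have codimension exactly $216$.
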